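\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fe{\mathfrak e}
\def\ff{\mathfrak f}\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fj{\mathfrak j}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fp{\mathfrak p}\def\ft{\mathfrak t}
\def\fH{\mathfrak H}
\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cR{\mathcal R}\def\cV{\mathcal V}
\def\cZ{\mathcal Z}
\def\bA{\mathbf A}\def\bF{\mathbf F}\def\bG{\mathbf G}\def\bH{\mathbf H}
\def\bP{\mathbf P}\def\bT{\mathbf T}\def\bW{\mathbf W}\def\bZ{\mathbf Z}
\def\gl{\lambda}\def\gs{\sigma}\def\eps{\varepsilon}
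\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\Ind{\operatorname{Ind}}\def\Hom{\operatorname{Hom}}\def\End{\operatorname{End}}
\def\ad{\operatorname{ad}}
\def\inp#1#2{\langle #1,#2\rangle}

\begin{document}
\title{The Maass--Selberg relations and the Plancherel decomposition for real spherical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Maass--Selberg relations for all series in the spectrum of a unimodular real spherical space $Z$. This determines the kernel of the Bernstein morphism and gives a unitary decomposition of $L^2(Z)$, with exact multiplicities, in terms of the twisted discrete series of the boundary degenerations of $Z$. We also show that these discrete series form full families of parabolically induced representations. The resulting Plancherel decomposition has the form known for groups and symmetric spaces.
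\end{abstract}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Eisenstein integrals are the eigenfunctions from which the continuous spectrum of a homogeneous space is assembled. They can be normalized in many ways. For a reductive symmetric space, van den Ban and Kuit \cite{BK} constructed a family of normalizations indexed by minimal parabolic subgroups, and showed that any two of them differ by a $C$-function. If the integrals are instead normalized by their behavior at infinity, then the $C$-functions become unitary \cite{Ban}. These are the Maass--Selberg relations. They tell exactly which wave packets coincide. In this way they fix the multiplicities in the Plancherel theorems of Harish-Chandra \cite{HC} for groups, and of Delorme \cite{Del} and van den Ban and Schlichtkrull \cite{BS} for symmetric spaces.

The natural setting for this theory is wider. A homogeneous space $Z=G/H$ of a real reductive group is called real spherical if a minimal parabolic subgroup $P$ has an open orbit in it. For $p$-adic spherical varieties, Sakellaridis and Venkatesh \cite{SV} described the expected form of the Plancherel theorem. They proved it for wavefront varieties under two hypotheses, generic injectivity and their discrete series conjecture. For unimodular real spherical spaces, Delorme, Knop, Kr\"otz and Schlichtkrull \cite{DKKS} constructed the Bernstein morphism, which maps the twisted discrete spectra of the boundary degenerations onto $L^2(Z)$. This determines the class of the Plancherel measure. To obtain the multiplicities one has to find the kernel of the morphism. Kuit and Sayag \cite{KuS} did so for the most continuous part of the spectrum. Delorme \cite{Del2} treated split groups, assuming an analogue of the discrete series conjecture. To our knowledge the general case has remained open. In the present paper we settle it, with no further hypothesis on $G$ or $Z$.

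We now describe the results. Attached to $Z$ are a Euclidean space $\fa_Z$, a set $S$ of spherical roots, and the little Weyl group $W$. Each $I\subseteq S$ determines a subspace $\fa_I$ of $\fa_Z$, a face $\fa_I^{--}$ of the negative chamber, and a boundary degeneration $Z_I$. The group $\exp\fa_I$ acts on $Z_I$ from the right, so that $L^2(Z_I)$ is a direct integral of representations $\cH_{I,\nu}$, for $\nu\in\fa_I$. Let $\cD_I$ be the direct integral of their discrete parts.

All the spaces $Z_I$ have the same open $P$-orbits. We may therefore view the $L^2(Z_I)$ as one Hilbert space with several actions of $G$. It carries a unitary group of translations $R_Y$, for $Y\in\fa_Z$. The Bernstein morphism $B_I:L^2(Z_I)\to L^2(Z)$ is an intertwining operator normalized by
\[
\tag{I.1}
\lim_{t\to\infty}\|B_IR_{tY}g-R_{tY}g\|=0\qquad(Y\in\fa_I^{--}).
\]
Let $W(I,J)$ be the set of isomorphisms $\fa_I\to\fa_J$ induced by elements of $W$. In Theorem \ref{t:MS} we construct \emph{unitary} intertwining operators $S_w:\cD_I\to\cD_J$, for $w\in W(I,J)$, such that
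\[
\tag{I.2}
B_JS_w=B_I,\qquad S_vS_w=S_{vw},\qquad S_wR_Y=R_{wY}S_w .
\]
We show that the vectors $g-S_wg$ span the kernel of $\bigoplus_I\cD_I\to L^2(Z)$. Together with the results of Section \ref{s:families} this gives the Plancherel decomposition
\[
\tag{I.3}
L^2(Z)\simeq\bigoplus_{I\subseteq S}\ \bigoplus_{\xi}\ m_I(\xi)\int^\oplus_{\fa_I^{--}}\Ind_{P_I}^G(\xi\otimes e^{i\nu})\,d\nu ,
\]
see Theorem \ref{t:Plancherel}. Here $P_I$ is a parabolic subgroup with Levi component $L_I=Z_G(\fa_I)$, and $\xi$ runs over the irreducible unitary representations of $L_I$ with real infinitesimal character. The number $m_I(\xi)$ is the multiplicity of $\Ind_{P_I}^G(\xi\otimes e^{i\nu})$ as a subrepresentation of $\cH_{I,\nu}$. It is finite and almost everywhere independent of $\nu$, see Theorem \ref{t:families}. This last fact is a real analogue, at the level of unitary representations, of the discrete series conjecture of \cite{SV}.

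The proof of (I.2) has three parts. In Section \ref{s:inf} we show that the infinitesimal character of an irreducible subrepresentation of $\cH_{I,\nu}$ has an imaginary part of length at most $|\nu|$. Combined with Knop's invariant differential operators \cite{Kn1}, this shows that the orbit $W\nu$ is preserved by the Bernstein morphisms. The use of Knop's operators for such a purpose is due to Delorme \cite{Del2}.

In Section \ref{s:constant} we give a short new construction of the Bernstein morphisms. It yields the approximation by constant terms in operator norm. As in \cite{DKKS}, it relies on the theorem of Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS} on the real parts of infinitesimal characters.

In Section \ref{s:MS} we use an argument in the spirit of time dependent scattering theory \cite{Enss}. We construct a unitary one-parameter group that commutes with $G$ and translates each discrete constant term of a given vector. Exactly one of these terms moves into the negative chamber. If that term vanishes, then the mass of the vector has nowhere to go, and the vector is zero.

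We do not classify the twisted discrete series, and we do not study the meromorphic continuation of $S_w$ in $\nu$.

\section{Notation and preliminaries}\label{s:notation}

Algebraic groups and varieties are written in boldface. Let $\bG$ be a connected reductive group over $\R$ and $G=\bG(\R)$. We fix a Cartan involution $\theta$ with maximal compact subgroup $K$, and a compatible minimal parabolic subgroup $P=MAN$ with Lie algebra $\fp$. We identify $\fg_\C$ with its dual by an invariant form $\inp{\cdot}{\cdot}$ for which $-\inp{\cdot}{\theta\cdot}$ is an inner product on $\fg$.

Let $\ft$ be a Cartan subalgebra of $\fm$, put $\fj=\fa\oplus i\ft$, and let $W_\C$ be the Weyl group of $\fj_\C$. Infinitesimal characters are elements of $\fj_\C/W_\C$, and their real and imaginary parts are taken relative to $\fj$. We fix a complex Borel subgroup of $\bP$ whose Lie algebra contains $\fj$, with half sum of roots $\rho$. A rational eigenfunction of this Borel subgroup is called a highest weight function.

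In a unitary representation of $G$ we write $\|\cdot\|_s$ for the Sobolev norm of order $s$. Put $\Delta=-\sum X_i^2$ for an orthonormal basis of $\fg$, and let $\Pi_r$ be the spectral projection of $\Delta$ for $[0,r]$. All Sobolev norms are equivalent on the image of $\Pi_r$, and intertwining operators commute with $\Pi_r$.

Let $\bZ=\bG/\bH$, where $\bH$ is defined over $\R$ and $\bH(\R)$ is unimodular. We assume that $\bP$ has an open orbit $\bZ^\circ$ in $\bZ$. Let $Z$ be a union of $G$-orbits in $\bZ(\R)$ and put $Z^\circ=Z\cap\bZ^\circ$. We equip $Z$ with the measure given by an invariant algebraic density, and write $\pi$ for the regular representation. The identity component of $\bH$ is normal in the stabilizer of a nonzero vector of $\bigwedge^{\dim\fh}\fh\subseteq\bigwedge\fg$. Hence $\bZ$ is quasi-affine.

By the local structure theorem \cite{KKS,KK} there is a parabolic subgroup $\mathbf{LU}\supseteq\bP$, with $\mathbf L\supseteq\mathbf{MA}$, such that $\bZ^\circ\simeq\mathbf U\times\bF$. Here $\bF$ is an $\mathbf L$-orbit on which the noncompact simple factors of $\mathbf L$ act trivially. Let $\bA_Z$ be the image of $\bA$ in $\operatorname{Aut}(\bF)$. We identify its real Lie algebra $\fa_Z$ with the orthocomplement in $\fa$ of the kernel. The torus $\bA_Z$ acts on $\bZ^\circ$ through the factor $\bF$, and this action commutes with $\bP$. For $Y\in\fa_Z$ we write it as $x\mapsto xe^Y$. The operators
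\[
R_Yf(x)=e^{\inp{\rho}{Y}}f(xe^{-Y})
\]
are unitary on $\cH:=L^2(Z^\circ)=L^2(Z)$. They form a multiple of the regular representation of $\fa_Z$. Let $\partial_Y$ be the differential operator generating $R_{tY}$. We fix a smooth map $\fH:Z^\circ\to\fa_Z$ with
\[
\fH(manxe^Y)=\fH(x)+\mathrm{pr}_{\fa_Z}(\log a)+Y .
\]
An algebraic differential operator $D$ on $\bZ^\circ$ is a finite sum of operators $D_m$, for $m\in\fa_Z^*$, with $R_{-Y}D_mR_Y=e^{m(Y)}D_m$. The $m$ with $D_m\ne0$ are called the weights of $D$.

We shall use the following known results.

\medskip\noindent
(A) \emph{Spherical roots} \cite{KKSS,KK}. There is a linearly independent set $S\subseteq\fa_Z^*$ whose reflections generate a finite group $W$, with closed chamber $\fa_Z^-=\{Y:\gs(Y)\le0\text{ for }\gs\in S\}$. The weights of $\pi(X)$, for $X\in\fg$, lie in the cone $\R_{\ge0}S$.

For $I\subseteq S$ let $\fa_I$ be the annihilator of $I$ in $\fa_Z$ and put $A_I=\exp\fa_I$. Let $\fa_I^{--}$ be the set of $Y\in\fa_I$ with $\gs(Y)<0$ for $\gs\notin I$. If $D$ has its weights in $\R_{\ge0}S$, let $D_I$ be the sum of the $D_m$ with $m\in\R_{\ge0}I$. The map $D\mapsto D_I$ is multiplicative.

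\medskip\noindent
(B) \emph{Boundary degenerations} \cite{KK,DKKS}. A smooth fan with support $\fa_Z^-$ determines a smooth $\bG$-variety with open orbit $\bZ$. This variety contains $\bZ^\circ\times^{\bA_Z}\overline\bA_Z$ as an open $\bP$-stable subset, where $\overline\bA_Z$ is the toric variety of the fan. Each cone corresponds to a $\bG$-orbit. If the relative interior of the cone lies in $\fa_I^{--}$, then the open $\bG$-orbit in the normal bundle of this orbit is denoted by $\bZ_I$. It is unimodular and real spherical, its open $\bP$-orbit is $\bZ^\circ$, and its set of spherical roots is $I$. An element $X\in\fg$ acts on it by $\pi(X)_I$.

In particular, $\bZ_I$ does not depend on the choices, $(\bZ_J)_I=\bZ_I$ for $I\subseteq J$, and the action of $A_I$ extends to $\bZ_I$ and commutes with $\bG$. We write $g\cdot_Ix$ for the action on $\bZ_I$ and put $Z_I=G\cdot_IZ^\circ$.

For $J\subseteq S$, a \emph{$J$-region} is a set
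\[
\Omega=\{x\in\cK e^{\fa_Z}:\gs(\fH(x))\le b\text{ for all }\gs\in J\},
\]
with $\cK\subseteq Z^\circ$ compact and $b\ge0$.

\medskip\noindent
(C) \emph{Polar decomposition and orbits} \cite{KKSS,KK,KS}. We have $Z_J=\cV_0\cdot_J\Omega_0$ for some compact set $\cV_0\subseteq G$ and some $J$-region $\Omega_0$. The group $P$ has finitely many orbits in $Z_J$.

\medskip\noindent
(D) \emph{Knop's operators} \cite{Kn1,Kn2,KK}. Let $\fb\subseteq\fj$ be the span of the weights of the highest weight functions on $\bZ$. It contains $\fa_Z$. The complex little Weyl group $\bW$ is a subgroup of $W_\C$ which preserves $\rho+\fb$. For each $\bW$-invariant polynomial $p$ on $\rho+\fb_\C$ there is an invariant differential operator $D_p$ on $\bZ$ which acts by the scalar $p(\chi+\rho)$ on the isotypic component of $\C[\bZ]$ of highest weight $\chi$. The cone $\fa_Z^-$ lies in a closed chamber for $\bW$, and every element of $W$ is induced by an element of $\bW$. Thus
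\begin{equation}\label{e:orbits}
\bW Y\cap\fa_Z=WY\qquad(Y\in\fa_Z).
\end{equation}

For $\nu\in\fa_J$ let $\cH_{J,\nu}$ be the Hilbert space of functions on $Z_J$ that satisfy $R_Yf=e^{i\inp{\nu}{Y}}f$ for $Y\in\fa_J$ and are square integrable modulo $A_J$. It carries a unitary representation of $G$. Its irreducible subrepresentations are the \emph{twisted discrete series} of $Z_J$. Their closed span is denoted by $\cH_{J,\nu}^{\rm disc}$.

\medskip\noindent
(E) \emph{Real parts} \cite{KKOS}. The real parts of the infinitesimal characters of the twisted discrete series of $Z_J$ lie in a lattice of $\fj$ which does not depend on $\nu$.

\medskip\noindent
(F) \emph{Reduction to real infinitesimal character} (\cite[Thm.\ 16.10]{Knapp}; see also \cite{ALTV}). Let $\mu\in\fa$ and let $Q$ be a parabolic subgroup with Levi component $Z_G(\mu)$. If $\xi$ is an irreducible unitary representation of $Z_G(\mu)$ with real infinitesimal character, then $\Ind_Q^G(\xi\otimes e^{i\mu})$ is irreducible. Its class is independent of $Q$ and determines the class of $\xi$. Every irreducible unitary representation of $G$ arises in this way for some $\mu$.

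\section{The degenerations on a single Hilbert space}

\begin{lemma}\label{l:limit}
Let $I\subseteq J$, and let $Y_n\in\fa_Z$ satisfy $\gs(Y_n)=0$ for $\gs\in I$ and $\gs(Y_n)\to-\infty$ for $\gs\in J\setminus I$. If $x_n\to x$ in $Z^\circ$ and $g\cdot_Ix\in\bZ^\circ$, then
\[
\big(g\cdot_J(x_ne^{Y_n})\big)e^{-Y_n}\to g\cdot_Ix .
\]
\end{lemma}

\begin{proof}
We may assume that $J=S$, and we may pass to subsequences. Then $Y_n=\sum_{i\le k}t_{n,i}Y^i+Y_n'$, where the $Y^i$ are the generators of a cone of the fan, $t_{n,i}\to\infty$, and $Y_n'$ converges in $\fa_I$. The relative interior of this cone lies in $\fa_I^{--}$. As $A_I$ commutes with the action $\cdot_I$, we may assume that $Y_n'=0$.

Near the corresponding orbit there are local coordinates $(v,z_1,\dots,z_k)$ in which the boundary divisors are $z_i=0$, and in which $e^{tY^i}$ multiplies $z_i$ by $e^{-t}$. Since $g$ preserves each divisor, it has the form $(v,z)\mapsto(v'(v,z),(z_iu_i(v,z))_i)$ with $v'$ and $u_i$ smooth. The rescaled maps converge to $(v,z)\mapsto(v'(v,0),(z_iu_i(v,0))_i)$. This is the action of $g$ on the normal bundle.
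\end{proof}

It follows that $Z_I\cap\bZ^\circ=Z^\circ$. The $\bP$-invariant density on $\bZ^\circ$ is unique up to a scalar, so we may identify $L^2(Z_I)$ with $\cH$. We write $\cH_I$ for $\cH$ equipped with the regular representation $\pi_I$ of $Z_I$. The $\pi_I$ agree on $P$, and $\cH_I=\int^\oplus_{\fa_I}\cH_{I,\nu}\,d\nu$. In the setting of the lemma,
\begin{equation}\label{e:strong}
R_{-Y_n}\pi_J(g)R_{Y_n}\to\pi_I(g)\quad\text{strongly.}
\end{equation}
Indeed, on $C_c(Z^\circ)$ we have convergence almost everywhere, and all the operators are unitary.

\begin{lemma}\label{l:bound}
Let $D$ be an algebraic differential operator of order $k$ on $\bZ^\circ$.
\begin{enumerate}
\item[\rm(a)] Let $D$ have the single weight $m$, let $\cK\subseteq Z^\circ$ be compact, and let $(u_i)$ be a basis of $U_k(\fp)$. Then $|Df|\le Ce^{m\circ\fH}\sum_i|\pi(u_i)f|$ on $\cK e^{\fa_Z}$.
\item[\rm(b)] If $D$ is invariant on $\bZ_J$ and has its weights in $\R_{\ge0}J$, then $\|Df\|_s\le C_s\|f\|_{s+k}$ in $\cH_J$.
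\end{enumerate}
\end{lemma}

\begin{proof}
The vector fields from $\fp$ span the tangent spaces of $Z^\circ$. This gives (a) on $\cK$. As they commute with the $R_Y$, the estimate extends to $\cK e^{\fa_Z}$. In (b) we conclude that $|Df|$ is dominated on $\Omega_0$ by the derivatives $|\pi_J(u)f|$ of order at most $k$. By invariance and (C) the same holds on $Z_J$.
\end{proof}

We write $\|f\|_\Omega$ for the $L^2$-norm of $f$ over a set $\Omega$. For elements of $\cH_{J,\nu}$ it is taken modulo $A_J$. Fix a compact neighborhood $\cV$ of $e$ in $G$.

\begin{lemma}\label{l:tight}
Let $\eps>0$ and $s>\frac12\dim G$. For every sufficiently large $J$-region $\Omega$ the following holds.
\begin{enumerate}
\item[\rm(a)] For all $x\in Z_J$, the set of $g\in\cV$ with $g\cdot_Jx\notin\Omega$ has measure at most $\eps$.
\item[\rm(b)] In $\cH_J$ and in each $\cH_{J,\nu}$ we have $\|f\|_{Z_J\setminus\Omega}\le\eps\|f\|_s$.
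\end{enumerate}
\end{lemma}

\begin{proof}
By (C) it suffices to prove (a) for $x\in\Omega_0$, after enlarging $\cV$. Suppose that it fails for a cofinal increasing sequence of regions $\Omega_n$ and points $y_n\in\Omega_0$. After passing to a subsequence we may write $y_n=x_ne^{Y_n}$ as in Lemma \ref{l:limit}, for some $I\subseteq J$. For almost every $g$ we have $g\cdot_Ix\in Z^\circ$, and then $g\cdot_Jy_n\in\Omega_n$ for large $n$. Dominated convergence gives a contradiction.

By (a), the invariance of the measure and the Sobolev inequality on $G$,
\[
\operatorname{vol}(\cV)\,\|f\|^2_{Z_J\setminus\Omega}
\le\eps\int\sup_{g\in\cV}|f(g\cdot_Jx)|^2\,dx\le C\eps\|f\|_s^2 .
\]
Since $C$ is independent of $\Omega$, this proves (b).
\end{proof}

For a $J$-region $\Omega$ and $I\subseteq J$ we put
\[
\Omega(I,T)=\{x\in\Omega:\gs(\fH(x))\le-T\text{ for all }\gs\in J\setminus I\}.
\]
The complement in $\Omega$ of the union of the sets $\Omega(J\setminus\gs,T)$, for $\gs\in J$, is called a \emph{$J$-core}. It is $A_J$-invariant and relatively compact in $Z^\circ$ modulo $A_J$.

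\begin{lemma}\label{l:compact}
Let $\Gamma$ be a $J$-core.
\begin{enumerate}
\item[\rm(a)] The operator $1_\Gamma\Pi_r$ is compact on each $\cH_{J,\nu}$.
\item[\rm(b)] Let $B$ be a bounded operator on $\cH_J$ that commutes with $R_Y$ for $Y\in\fa_J$. If $Y'\in\fa_Z\setminus\fa_J$, then $1_\Gamma\Pi_rBR_{tY'}\to0$ strongly as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Rellich's lemma. The flow $e^{tY'}$ is proper on $Z^\circ/A_J$, so $R_{tY'}\to0$ weakly on each $\cH_{J,\nu}$. Since $B$ is decomposable, (b) follows from (a) and dominated convergence.
\end{proof}

\begin{lemma}\label{l:ell}
There is a smooth $K$-invariant map $\ell:Z\to\fa_Z$ with the following properties. We have $\ell(xe^Y)=\ell(x)+Y$ for $Y\in\fa_S$. The function $\pi(u)\ell$ is bounded for $u\in\fg U(\fg)$, and $\ell-\fH$ is bounded on each $S$-region.
\end{lemma}

\begin{proof}
Choose simple submodules $E_i\subseteq\C[\bZ]$ whose highest $\fa$-weights $\chi_i$ form a basis of $\fa_Z^*$. Define $\ell$ by requiring $e^{-\chi_i(\ell(x))}$ to be the norm of evaluation at $x$, for a $K$-invariant Hermitian norm on $E_i^*$. The first two properties are then clear.

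The space of $\fn$-invariants in $E_i$ is $\bP$-stable, so it has no common zero on $\bZ^\circ$. Its elements satisfy $f(xe^Y)=e^{-\chi_i(Y)}f(x)$. By (A), every element of $E_i$ is a sum of functions satisfying $f(xe^Y)=e^{(m-\chi_i)(Y)}f(x)$ with $m\in\R_{\ge0}S$. This gives the last property.
\end{proof}

\section{Invariant differential operators}

The map $p\mapsto D_p$ is an algebra homomorphism, since a differential operator on a quasi-affine variety is determined by its action on regular functions. If $z$ lies in the center $\cZ(\fg)$ of $U(\fg)$, then $\pi(z)=D_p$, where $p$ is the restriction of the Harish-Chandra image of $z$. For $Y\in\fa_Z$ we put
\[
q_Y(t,\gl)=\prod_{w\in W_\C}(t-\inp{w\gl}{Y}),\qquad
q^0_Y(t,\gl)=\prod_{w\in\bW}(t-\inp{w\gl}{Y}).
\]

\begin{lemma}\label{l:Knop}
The weights of $D_p$ lie in $\R_{\ge0}S$. The operator $D_{p,I}:=(D_p)_I$ is invariant on $\bZ_I$ and commutes with all invariant operators. If $Y\in\fa_I$ and $\sum_kt^kp_k(\gl)$ is one of the polynomials $q_Y$ and $q_Y^0$, then
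\begin{equation}\label{e:identity}
\sum_k\partial_Y^kD_{p_k,I}=0 .
\end{equation}
\end{lemma}

\begin{proof}
The operator $D_p$ satisfies a monic equation over $\pi(\cZ(\fg))$. Let $Y\in\fa_Z^-$, and suppose that the maximum of $m(Y)$ over the weights of $D_p$ is positive. By (A), the equation shows that the sum of the components attaining this maximum is nilpotent. This is impossible, since the differential operators on $\bZ^\circ$ form a domain. The first assertion follows.

The operator $D_{p,I}$ commutes with $\pi_I(\fg)$, so it extends to an invariant operator on $\bZ_I$. A highest weight function $f$ of weight $\chi$ is a quotient $f_1/f_2$ of two regular ones. As $f_2^{-k}D_p(f_1f_2^k)$ is polynomial in $k$, we get $D_pf=p(\chi+\rho)f$. Moreover $\partial_Yf=\inp{\chi+\rho}{Y}f$ for all $Y\in\fa_Z$. Hence $(D_p)_mf=0$ for $m\ne0$, and so $D_{p,I}f=p(\chi+\rho)f$.

Thus $D_{p,I}$ acts by $p(\chi+\rho)$ on the isotypic components of $\C[\bZ_I]$. Since $\bZ_I$ is quasi-affine, the remaining assertions follow.
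\end{proof}

By Lemma \ref{l:bound}, $D_{p,I}$ and its formal adjoint act continuously on the smooth vectors $\cH_I^\infty$. They are adjoint to each other there, since $C_c^\infty(Z_I)$ is dense. They commute with $\Delta$, and hence restrict to bounded operators on each $\Pi_r\cH_I$. By Lemma \ref{l:Knop} these restrictions form a commuting family of normal operators.

We obtain a joint spectral measure $E_I$ on $(\rho+\fb_\C)/\bW$. It commutes with $\pi_I$ and with $R_Y$ for $Y\in\fa_I$, and it has compact support on each $\Pi_r\cH_I$. We denote the spectral variable by $\gl$, and view $\bW$-invariant Borel functions of $\gl$ as operators on each $\cH_I$. The class of $\gl$ modulo $W_\C$ is the infinitesimal character.

\section{Infinitesimal characters of twisted discrete series}\label{s:inf}

The first three steps of the following proof adapt the method of \cite{KKOS}, in which an $N$-fixed distribution is followed along a ray by means of a limit of stabilizers.

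\begin{thm}\label{t:imag}
If $V\subseteq\cH_{J,\nu}$ is an irreducible subrepresentation with infinitesimal character $\Lambda$, then $|\Im\Lambda|\le|\nu|$.
\end{thm}

\begin{proof}
We may assume that $J=S$. We write $\fh_x$ for the stabilizer of $x$ in $\fg$, and identify $T_x^*Z$ with $\fh_x^\perp$. For $Y\in\fa_S$ let $r_Y$ be the invariant regular function on $T^*Z$ given by evaluation on the vector field that generates $x\mapsto xe^{tY}$.

\emph{Step 1: an equivariant distribution.}
By (F) and the subrepresentation theorem, $V^\infty$ embeds in a principal series $\Ind_P^G(\gamma\otimes e^{\gl})$, where $\gamma\in\widehat M$, the element $\mu:=\Im\gl\in\fa$ is dominant, and $\inp{\Re\gl}{\mu}=0$. We must show that $|\mu|\le|\nu|$.

Compose the orthogonal projection $\cH_{S,\nu}^\infty\to V^\infty$ with evaluation at $e$. This gives a nonzero generalized function $u$ on $Z$, with values in the space of $\gamma$, such that
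\begin{equation}\label{e:equivariance}
u(manxe^Y)=a^{\gl+\rho}e^{\inp{\rho+i\nu}{Y}}\gamma(m)u(x)\qquad(Y\in\fa_S).
\end{equation}
By continuity, the components of $u$ are finite sums $\sum\pi(v_i)f_i$ with $v_i\in U(\fg)$ and $f_i\in\cH_{S,-\nu}$.

Let $\omega_y\in\bigwedge^{\dim Z}\fh_y^\perp$ be the invariant volume form at $y$, defined up to sign. For a left invariant metric on $G$, the Jacobian of $g\mapsto gy$ is a fixed multiple of $\|\omega_y\|$. The fibers of these maps form a semialgebraic family, so their volumes in $\cV$ are uniformly bounded. Hence
\[
\int_\cV|f(gy)|^2\,dg\le C\|\omega_y\|^{-1}\int_{\cV y}|f|^2 .
\]
By Lemma \ref{l:ell}, the fibers of $\cV y\to Z/A_S$ are uniformly bounded. Thus for $\phi$ in a bounded set of test functions supported in $\cV$,
\begin{equation}\label{e:upper}
\Big|\int_G\phi(g)u(gy)\,dg\Big|\le\|\omega_y\|^{-1/2}\epsilon(y),
\end{equation}
where $\epsilon$ is a bounded function on $Z/A_S$ that vanishes at infinity.

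\emph{Step 2: a covector.}
By (C) there is an orbit $Px$ which is open in the support of $u$. It is stable under the connected group $A_S$. The leading transversal symbol of $u$ at $x$ is a nonzero invariant of the stabilizer of $x$ in $\fp\oplus\fa_S$. A hyperbolic element of this stabilizer acts on the space of such symbols by an operator with real eigenvalues, plus $i$ times the value of the real character $(\mu,\nu)$ of $\fp\oplus\fa_S$. Hence this character vanishes on the hyperbolic elements of the stabilizer.

The character also vanishes on elliptic and nilpotent elements, so it vanishes on the whole stabilizer, which is algebraic. It therefore defines a linear form on $T_x(Px)$. Extending this form to $T_xZ$, we obtain
\[
\zeta\in\fh_x^\perp\cap(\mu+\fn),\qquad r_Y(x,\zeta)=\inp{\nu}{Y}\quad(Y\in\fa_S).
\]

Let $\fg^k$ be the $k$-eigenspace of $\ad\mu$, and put $x_t=\exp(-t\mu)x$. As $t\to\infty$, the algebra $\fh_{x_t}$ converges to the graded subalgebra $\fh_\infty$ spanned by the lowest components of the elements of $\fh_x$. Also $e^{-t\ad\mu}\zeta$ converges to an element $\zeta_\infty\in\fh_\infty^\perp$ which lies in $\mu+(\fn\cap\fg^0)$.

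For $k\ne0$ the map $\ad\zeta_\infty$ is injective on $\fg^k$ and sends $\fh_\infty^k$ into $(\fh_\infty^\perp)^k$. The latter space has dimension $\dim\fg^k-\dim\fh_\infty^{-k}$. Put $\tau_\pm=\sum_{k>0}k\dim(\fg^{\pm k}/\fh_\infty^{\pm k})$. Then
\begin{equation}\label{e:isotropic}
\tau_++\tau_-\ge\sum_{k>0}k\dim\fg^k=2\inp{\rho}{\mu},
\end{equation}
and equality implies that
\begin{equation}\label{e:lagrangian}
(\fh_\infty^\perp)^k\subseteq[\fh_\infty,\zeta_\infty]\qquad(k\ne0).
\end{equation}
The line through $\omega_{x_t}$ converges to the top exterior power of $\fh_\infty^\perp$. Therefore $\|\omega_{x_t}\|\asymp e^{t(\tau_+-\tau_-)}$.

\emph{Step 3: a lower bound.}
An element of $\fg$ lies in $\fp$ if and only if its lowest component does. Hence $\fp\cap\fh_{x_t}\to\fp\cap\fh_\infty$, and so $\fp+\fh_{x_t}\to\fp+\fh_\infty$. Choose a graded complement $\ff\subseteq\theta\fn$ to $\fp+\fh_\infty$. The trace of $\ad\mu$ on $\ff$ is $-\tau_-$. The space $\ff$ is complementary to $\fp+\fh_{x_t}$ for large $t$, and hence for all $t$.

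We may thus form the generalized functions $u_t(z)=u(\exp(z)x_t)$, for $t\ge0$, on a small ball in $\ff$. The function $u_0$ is a nonzero combination of derivatives of the Dirac measure at $0$. By (\ref{e:equivariance}),
\[
u_t(z)=e^{-t\inp{\gl+\rho}{\mu}}u_0(e^{t\ad\mu}z).
\]
Let $\phi_2$ be a test function that equals a monomial in eigencoordinates near $0$, with $u_0(\phi_2)\ne0$. Then $|u_t(\phi_2)|\ge ce^{t(\tau_--\inp{\rho}{\mu})}$ for some $c>0$.

Let $\fe$ be a complement to $\fp\cap\fh_\infty$ in $\fh_\infty$. Choose linear maps $e_t:\fe\to\fh_{x_t}$ that converge to the inclusion. The maps $(p,z,s)\mapsto p\exp(z)\exp(e_ts)$ on $P\times\ff\times\fe$ converge smoothly to a local chart of $G$. In these charts, $u(gx_t)$ is independent of $s$ and transforms in $p$ by (\ref{e:equivariance}). Push forward a fixed density $\phi_1(p)\phi_2(z)\phi_3(s)$, where $\phi_1$ and $\phi_3$ are nonnegative bump functions of small support. For large $t$ this gives a bounded family of test functions on $G$. Now (\ref{e:upper}) yields
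\[
\exp\big(t(\tfrac12(\tau_++\tau_-)-\inp{\rho}{\mu})\big)\le C\epsilon(x_t).
\]
So equality holds in (\ref{e:isotropic}), and $x_t$ stays in a compact subset of $Z/A_S$.

\emph{Step 4: a fixed point.}
Choose $t_n\to\infty$ and $Y_n\in\fa_S$ such that $x_{t_n}e^{Y_n}$ converges to a point $y\in Z$. Then $\fh_y=\fh_\infty$ and $r_Y(y,\zeta_\infty)=\inp{\nu}{Y}$.

The quotient of $\bZ$ by the subtorus of $\bA_Z$ with Lie algebra $\fa_S$ is homogeneous, so it embeds equivariantly in a projective space. There every trajectory of $\exp(-t\mu)$ converges to a fixed point. Hence there is a $Y\in\fa_S$ whose vector field agrees at $y$ with that of $\mu$. This means that $r_Y(y,\eta)=\inp{\eta}{\mu}$ for $\eta\in\fh_y^\perp$. Taking $\eta=\zeta_\infty$ we get
\begin{equation}\label{e:munu}
|\mu|^2=\inp{\nu}{Y}.
\end{equation}

\emph{Step 5: the length of $Y$.}
For $\eta\in\fg_\C$ let $[\eta]\in\fj_\C$ be conjugate to its semisimple part. Consider the invariant regular function
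\[
F(x,\eta)=\prod_{w\in W_\C}\big(r_Y(x,\eta)-\inp{w[\eta]}{\mu}\big)
\]
on $T^*\bZ$. It vanishes at $(y,\eta)$ if $\eta\in(\fh_y^\perp)^0$, because $\eta$ then commutes with $\mu$. By (\ref{e:lagrangian}), the conjugates of $(\fh_y^\perp)^0$ under the stabilizer of $y$ fill a neighborhood of $\zeta_\infty$ in $\fh_y^\perp$. Thus $F$ vanishes on $T^*_y\bZ$, and hence everywhere.

Now let $x\in Z^\circ$, and let $\eta$ be the differential of $\inp{Y}{\fH}$ at $x$. Then $\eta\in Y+\fn$ and $r_Y(x,\eta)=|Y|^2$. So $|Y|^2=\inp{wY}{\mu}$ for some $w$, which gives $|Y|\le|\mu|$. By (\ref{e:munu}) we conclude that $|\mu|\le|\nu|$.
\end{proof}

\section{Constant terms and Bernstein morphisms}\label{s:constant}

Let $I\subsetneq J$. Fix $Y\in\fa_I$ with $\gs(Y)<0$ for $\gs\in J\setminus I$. For $\delta>0$ let $\Sigma_\delta$ be the set of $\gl$ for which each root of $q_Y(\cdot,\gl)$ has real part zero or of absolute value at least $\delta$. These sets exhaust the parameter space as $\delta\to0$. Let $\omega_1(\gl)<\omega_2(\gl)<\cdots$ be the real solutions of $q_Y(i\omega,\gl)=0$. We let $e^{it\omega_j}$ be zero where $\omega_j$ is undefined.

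The next result is an operator version of Harish-Chandra's theory of the constant term. For individual eigenfunctions on $Z$ that theory is developed in \cite{DKS}.

\begin{prop}\label{p:constant}
There is a bounded operator $C_I^J:\cH_J\to\cH_I$ which intertwines $\pi_J$ with $\pi_I$ and $E_J$ with $E_I$, which commutes with $A_J$, and which satisfies
\begin{equation}\label{e:approx}
\lim_{T\to\infty}\big\|1_{\Omega(I,T)}(1-C_I^J)\Pi_rE_J(\Sigma_\delta)\big\|=0
\end{equation}
for all $r,\delta>0$ and all $J$-regions $\Omega$.
\end{prop}

\begin{proof}
Consider $F(t)=1_\Omega R_{-tY}$ as an operator on $\cE=\Pi_rE_J(\Sigma_\delta)\cH_J$. By Lemma \ref{l:bound}(a) it is smooth in $t$, with bounded derivatives. Write $q_Y=\sum t^kp_k$. By (\ref{e:identity}), the weights $m$ of $D=\sum\partial_Y^kD_{p_k,J}$ lie in $\R_{\ge0}J$ and satisfy $m(Y)\le-\eps$ for some $\eps>0$. On $\Omega e^{tY}$ we have $e^{m\circ\fH}\le Ce^{-\eps t}$. Hence
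\[
\sum_k(-1)^kF^{(k)}(t)\,p_k(\gl)=1_\Omega R_{-tY}D=O(e^{-\eps t})
\]
in operator norm. Lemma \ref{l:ODE} gives $F(t)=F^0(t)+o(1)$.

The set $\Sigma_\delta$ is a countable union of Borel sets $\Sigma'$ on each of which the number of the $\omega_j$ is constant and their gaps are bounded below. By the same lemma, the averages of $F(t)e^{it\omega_j}$ converge on $E_J(\Sigma')\cE$. As $\Omega$, $r$ and $\delta$ are arbitrary, the contractions
\[
\frac1\tau\int_0^\tau R_{-tY}e^{it\omega_j}\,dt
\]
converge weakly on $\cH_J$ to a contraction $C_j$. Put $C_I^J=\sum_jC_j$. Since $R_{-tY}C_j=C_je^{-it\omega_j}$, the lemma shows that $F^0(t)=1_\Omega R_{-tY}C_I^J$ on each $E_J(\Sigma')\cE$, and hence on $\cE$. Thus $1_{\Omega e^{tY}}(1-C_I^J)\to0$ in norm on $\cE$. For given $t$ the set $\Omega e^{tY}$ contains $\Omega(I,T)$ when $T$ is large. This proves (\ref{e:approx}).

Each $C_j$ commutes with $A_J$, and it intertwines $\pi_J$ with $\pi_I$ by (\ref{e:strong}). For $\phi\in C_c^\infty(Z^\circ)$ we have $R_{-tY}D_{p,J}^*R_{tY}\phi\to D_{p,I}^*\phi$. Hence $C_jD_{p,J}=D_{p,I}C_j$ on $\Pi_r\cH_J$. By the Fuglede--Putnam theorem, $C_j$ intertwines the spectral measures.
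\end{proof}

We put $C_J^J=1$, and
\[
B_I^J=(C_I^J)^*,\qquad\cD_J=\bigcap_{\gs\in J}\ker C^J_{J\setminus\gs}.
\]
The superscript $S$ will be omitted.

\begin{lemma}\label{l:discrete}
$\cD_J=\int^\oplus_{\fa_J}\cH_{J,\nu}^{\rm disc}\,d\nu$.
\end{lemma}

\begin{proof}
The space $\cD_J$ is invariant under $G$, $A_J$ and $E_J$. Let $\Sigma$ be the intersection of the sets $\Sigma_\delta$ belonging to the subsets $J\setminus\gs$. Let $\Pi$ be the projection onto $\Pi_rE_J(\Sigma)\cD_J$. By Lemma \ref{l:tight} and (\ref{e:approx}) there is a $J$-core $\Gamma$ with $\|(1-1_\Gamma)\Pi\|\le\frac12$. By Lemma \ref{l:compact}(a), almost all fibers of $\Pi$ have finite rank. As this holds for every $r$, almost all fibers of $E_J(\Sigma)\cD_J$ decompose discretely. Letting $\delta\to0$ we obtain one inclusion.

Conversely, let $I\subsetneq J$ and $Y\in\fa_I\setminus\fa_J$. Disintegrate $\cH_I$ under $A_J$. In the fibers $\partial_Y$ has no eigenvectors. By (\ref{e:identity}) the fibers then have no $\cZ(\fg)$-eigenvectors, and so no irreducible subrepresentations. Therefore almost all fibers of $C_I^J$ vanish on $\cH_{J,\nu}^{\rm disc}$.
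\end{proof}

\begin{cor}\label{c:spectrum}
\mbox{}
\begin{enumerate}
\item[\rm(a)] On $\cD_J$, the joint spectral measure of $(\gl,\nu)$ is concentrated on the set where $\nu\in\bW\Im\gl$.
\item[\rm(b)] The measure $E_J$ is concentrated on the set where $\Im\gl\in\bW\fa_Z$.
\item[\rm(c)] Formula {\rm(\ref{e:approx})} holds without the factor $E_J(\Sigma_\delta)$.
\end{enumerate}
\end{cor}

\begin{proof}
By (\ref{e:identity}) we have almost everywhere $q_Y^0(i\inp{\nu}{Y},\gl)=0$ for all $Y\in\fa_J$. One of the linear factors must vanish identically in $Y$. So for some $w\in\bW$ the orthogonal projection of $w\Im\gl$ onto $\fa_J$ is $\nu$. On $\cD_J$ we have $|\Im\gl|\le|\nu|$ by Theorem \ref{t:imag}. Hence $w\Im\gl=\nu$, which proves (a).

The operators $C^J_{J\setminus\gs}$ are jointly injective on $\cD_J^\perp$. By induction, a set is $E_J$-null if it is null for all $\cD_I$ with $I\subseteq J$. This gives (b). By (E) it also shows that $\Re\gl$ takes only finitely many values on $\Pi_r\cH_J$. Thus $\Pi_rE_J(\Sigma_\delta)=\Pi_r$ for small $\delta$, and (c) follows.
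\end{proof}

\begin{prop}\label{p:Bernstein}
Let $I\subseteq J$.
\begin{enumerate}
\item[\rm(a)] Let $Y\in\fa_Z$ satisfy $\gs(Y)\le0$ for $\gs\in I$ and $\gs(Y)<0$ for $\gs\in J\setminus I$. Then $(B_I^J-1)R_{tY}\to0$ strongly as $t\to\infty$.
\item[\rm(b)] If $J\subseteq J'$, then $B_J^{J'}B_I^J=B_I^{J'}$.
\item[\rm(c)] The space $\cD_J^\perp$ is the closed span of the spaces $B_{I'}^J\cD_{I'}$, for $I'\subsetneq J$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi\in C_c^\infty(Z^\circ)$ and $\phi_t=R_{tY}\phi$. By (A), the Sobolev norms of $\phi_t$ in $\cH_I$ and in $\cH_J$ are bounded for $t\ge0$. Hence $(1-\Pi_r)(B_I^J-1)\phi_t$ tends to zero in $\cH_J$ as $r\to\infty$, uniformly in $t$. For a fixed region $\Omega$ and any $T$, the support of $\phi_t$ eventually lies in $\Omega(I,T)$. So $\Pi_r(B_I^J-1)\phi_t\to0$ by the adjoint of Corollary \ref{c:spectrum}(c). This proves (a).

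Let $B$ be the difference of the two sides of (b), and let $Y\in\fa_I^{--}$. By (a), $BR_{tY}\to0$ strongly. By (\ref{e:identity}), $\cH_I$ is the sum of the subspaces on which $R_{tY}=e^{it\omega_j}$ for all $t$. For $g$ in such a subspace we have $\|BR_{tY}g\|=\|Bg\|$, since $B$ intertwines the spectral measures. Hence $B=0$.

Part (c) follows from (b) and the definition of $\cD_J$ by induction.
\end{proof}

The argument for (b) also shows that $B_I$ is the only bounded intertwining operator that satisfies (I.1). This is the characterization of the Bernstein morphisms given in \cite{SV}. Part (c) recovers the surjectivity theorem of \cite{DKKS}.

\section{The Maass--Selberg relations}\label{s:MS}

By Corollary \ref{c:spectrum}(b) and (\ref{e:orbits}), the orbit $\bW\Im\gl$ almost everywhere contains a unique point $\kappa(\gl)\in\fa_Z^-$. For $I\subseteq S$ let $\cH_J[I]$ be the spectral subspace of $\cH_J$ on which $\kappa\in\fa_I^{--}$. Then
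\begin{equation}\label{e:faces}
L^2(Z)=\bigoplus_{I\subseteq S}\cH_S[I].
\end{equation}

A \emph{chamber} of $\fa_I$ is a facet of the reflection arrangement of $W$ that is open in $\fa_I$. Each chamber $\fc$ has the form $w\fa_{I_0}^{--}$, with $w\in W$, for a unique set $I_0$. We call $I_0$ its \emph{type}. The restriction of $w$ to $\fa_{I_0}$ is also unique.

Let $\cD_I(\fc)$ be the part of $\cD_I$ on which $\nu\in\fc$. The space $\cD_I$ is the orthogonal sum of these parts. By Corollary \ref{c:spectrum}(a),
\begin{equation}\label{e:momentum}
\nu=w\kappa(\gl)\quad\text{on }\cD_I(\fc).
\end{equation}

\begin{thm}\label{t:main}
Let $\fc$ be a chamber of $\fa_I$ of type $I_0$. Then $B_I$ maps $\cD_I(\fc)$ unitarily onto $\cH_S[I_0]$.
\end{thm}

\begin{proof}
Write $\fc=w\fa_{I_0}^{--}$ and fix $Y\in\fa_I^{--}$. On each of the spaces $\cH_J[I_0]$ we define a unitary group by
\[
U_t=e^{it\inp{w\kappa(\gl)}{Y}} .
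\]
These groups commute with $G$ and are intertwined by the constant term maps and the Bernstein morphisms. Every chamber of type $I_0$ has the form $v\fc$, with $v\in W$ and $v\fa_I=\fa_J$ for some $J$. By (\ref{e:momentum}),
\begin{equation}\label{e:free}
U_t=R_{tvY}\quad\text{on }\cD_J(v\fc).
\end{equation}

Let $g\in\cD_I(\fc)$. Then $B_Ig\in\cH_S[I_0]$, and
\[
\|B_Ig\|=\|B_IU_tg\|=\|B_IR_{tY}g\|\to\|g\|
\]
by Proposition \ref{p:Bernstein}(a). Thus $B_I$ is isometric on $\cD_I(\fc)$.

Now let $f\in\Pi_r\cH_S[I_0]$ be orthogonal to $B_I\cD_I(\fc)$. It suffices to show that $f=0$. Fix an $S$-region $\Omega$. We claim that for all $J\subseteq S$,
\begin{equation}\label{e:escape}
\lim_{t\to\infty}\|U_tC_Jf\|_\Omega=0 .
\end{equation}
We use induction on $|J|$. Write $C_Jf=g+h$ with $g\in\cD_J$ and $h\in\cD_J^\perp$. Both terms lie in $\Pi_r\cH_J[I_0]$.

The vector $g$ is a sum of components in spaces $\cD_J(v\fc)$. Suppose that $vY\in\fa_Z^-$. Then $vY=Y$, so $v$ fixes $\fa_I$ pointwise, and $(J,v\fc)=(I,\fc)$. This component of $g$ is zero by the assumption on $f$. For every other component there is a $\gs\in S$ with $\gs(vY)>0$. As $\gs\circ\fH$ is bounded above on $\Omega$, we then have $1_\Omega R_{tvY}\to0$ strongly. By (\ref{e:free}), $\|U_tg\|_\Omega\to0$.

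Next we show that $\|U_th\|_\Gamma\to0$ for each $J$-core $\Gamma$. By Proposition \ref{p:Bernstein}(c), $h$ is a limit of sums of vectors $\Pi_rB_{I'}^Jg'$, with $I'\subsetneq J$ and $g'\in\cD_{I'}(v\fc)$. For such a vector,
\[
1_\Gamma U_t\Pi_rB_{I'}^Jg'=1_\Gamma\Pi_rB_{I'}^JR_{tvY}g'.
\]
The element $vY$ lies in a chamber of $\fa_{I'}$, and hence not in $\fa_J$. So the right-hand side tends to zero by Lemma \ref{l:compact}(b).

Finally, let $\Omega'\supseteq\Omega$ be a $J$-region and let $\eps>0$. For $\gs\in J$ we have $C^J_{J\setminus\gs}h=C_{J\setminus\gs}f$ by Proposition \ref{p:Bernstein}(b). By Corollary \ref{c:spectrum}(c) there is a $T$ such that
\[
\|U_th-U_tC_{J\setminus\gs}f\|_{\Omega'(J\setminus\gs,T)}\le\eps
\]
for all $t$ and all $\gs\in J$. If $\Gamma$ is the corresponding core, then
\[
\|U_th\|_\Omega\le\|U_th\|_\Gamma+|J|\eps+\sum_{\gs\in J}\|U_tC_{J\setminus\gs}f\|_\Omega .
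\]
The induction hypothesis now gives (\ref{e:escape}).

Take $J=S$. The Sobolev norms of $U_tf$ do not depend on $t$. By Lemma \ref{l:tight} we can therefore choose $\Omega$ such that $\|U_tf\|_\Omega\ge\frac12\|f\|$ for all $t$. Hence $f=0$.
\end{proof}

Let $\cF_I$ be the adjoint of $B_I:\cD_I\to L^2(Z)$. Let $n_I=\sum_J|W(I,J)|$ be the number of chambers of $\fa_I$.

\begin{thm}\label{t:MS}
For $w\in W(I,J)$ there is a unique bounded operator $S_w:\cD_I\to\cD_J$ such that $B_JS_w=B_I$ on $\cD_I$ and $S_wR_Y=R_{wY}S_w$ for $Y\in\fa_I$. These operators have the following properties.
\begin{enumerate}
\item[\rm(a)] Each $S_w$ is a unitary intertwining operator, and $S_vS_w=S_{vw}$.
\item[\rm(b)] On $\cD_I$ we have $\cF_JB_I=\sum_{w\in W(I,J)}S_w$.
\item[\rm(c)] The map $f\mapsto(n_I^{-1/2}\cF_If)_I$ is a unitary isomorphism from $L^2(Z)$ onto
\[
\Big\{(g_I)\in\bigoplus_{I\subseteq S}\cD_I:\ S_wg_I=g_J\text{ for all }I,J\text{ and }w\in W(I,J)\Big\}.
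\]
\item[\rm(d)] The kernel of $\sum B_I:\bigoplus\cD_I\to L^2(Z)$ is spanned by the vectors $g-S_wg$.
\end{enumerate}
\end{thm}

\begin{proof}
The second condition forces $S_w$ to map $\cD_I(\fc)$ into $\cD_J(w\fc)$. By Theorem \ref{t:main}, the first condition then has exactly one solution, namely
\[
S_w=(B_J|_{\cD_J(w\fc)})^{-1}B_I\quad\text{on }\cD_I(\fc).
\]
This operator intertwines the spectral measures, so it satisfies the second condition by (\ref{e:momentum}). Part (a) is now clear.

Let $g\in\cD_I(\fc)$. The component of $\cF_JB_Ig$ in $\cD_J(\fc')$ is zero unless $\fc'$ has the same type as $\fc$. In that case $\fc'=w\fc$ for a unique $w\in W(I,J)$, and the component is $S_wg$. This proves (b).

The map in (c) sends distinct summands of (\ref{e:faces}) to orthogonal subspaces. For $f\in\cH_S[J]$ we have $\|\cF_If\|^2=|W(J,I)|\,\|f\|^2$, and $n_I=n_J$ if $W(J,I)\ne\emptyset$. So the map is isometric. Its values are invariant families, since $S_w\cF_I=\cF_J$. An invariant family is determined by its components in the spaces $\cD_I(\fa_I^{--})$. By Theorem \ref{t:main} all values of these components are attained. This proves (c).

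By (c), the kernel in (d) is the orthocomplement of the invariant families. The orthogonal projection onto these families sends $g\in\cD_I$ to $n_I^{-1}\sum_J\sum_{w\in W(I,J)}S_wg$. This gives (d).
\end{proof}

\section{Families of twisted discrete series}\label{s:families}

Let $P_I$ be a parabolic subgroup with Levi component $L_I=Z_G(\fa_I)$. Let $\xi$ be an irreducible unitary representation of $L_I$ with real infinitesimal character $\Lambda$, and put $V_\nu=\Ind_{P_I}^G(\xi\otimes e^{i\nu})$ for $\nu\in\fa_I$. By (F), $V_\nu$ is irreducible for $\nu$ outside finitely many hyperplanes.

\begin{thm}\label{t:families}
There is an integer $m_I(\xi)\ge0$ such that $\dim\Hom_G(V_\nu,\cH_{I,\nu})=m_I(\xi)$ for almost all $\nu\in\fa_I$.
\end{thm}

\begin{proof}
We may assume that $I=S$. Let $\chi_\nu$ be the character of $\cZ(\fg)$ with parameter $\Lambda+i\nu$. For $\gs\in S$ choose $Y=Y_\gs\in\fa_{S\setminus\gs}$ with $\gs(Y)=-1$. Let $z_{\gs,k}\in\cZ(\fg)$ correspond to the coefficients of $q_Y$. By (\ref{e:identity}),
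\begin{equation}\label{e:indicial}
q_Y(\partial_Y,\Lambda+i\nu)=\sum_k\partial_Y^k\big(\chi_\nu(z_{\gs,k})-\pi(z_{\gs,k})\big)+D_\gs ,
\end{equation}
where the weights $m$ of $D_\gs$ lie in $\R_{\ge0}S$ and satisfy $m(Y)\le-\eps$ for some $\eps>0$.

The roots of $q_Y(\cdot,\Lambda+i\nu)$ have real parts $\inp{w\Lambda}{Y}$, which do not depend on $\nu$. Choose $c_1>0$ smaller than $\eps$ and than all nonzero numbers $|\inp{w\Lambda}{Y_\gs}|$. Choose $c>0$ with $c|S|<c_1$, and put
\[
\varpi=\exp\Big(-c\sum_{\gs\in S}\gs\circ\ell\Big),\qquad
\varpi_0=\exp\Big(-c\sum_{\gs\in S}\gs\circ\fH\Big).
\]
By Lemma \ref{l:ell} these weights are comparable on each $S$-region, and $\varpi$ is bounded below. Fix a large even $s$, and let $\cE_\nu$ be the space of $f\in\cH_{S,\nu}$ with $\|\varpi f\|_s<\infty$.

\emph{Step 1: every $\chi_\nu$-eigenvector $f\in\cH_{S,\nu}^\infty$ lies in $\cE_\nu$.}
By (\ref{e:indicial}), Lemma \ref{l:ODE} applies to the vector valued function $1_\Omega R_{-tY}f$. This function tends to zero, so its main term vanishes. We obtain $\|f\|_{\Omega(S\setminus\gs,T)}\le Ce^{-c_1T}\|f\|_s$, and hence $\|\varpi f\|_\Omega\le C\|f\|_s$.

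Apply this to $\pi(g)f$ and integrate over $g\in\cV$. For large $\Omega$, Lemma \ref{l:tight}(a) gives $\|\varpi f\|\le C\|f\|_s$. The same estimate holds for the derivatives of $f$.

\emph{Step 2: an a priori estimate.}
Fix $d\in\R$. For $f\in\cE_\nu$ put
\[
N(f)=\|\varpi(\Delta-d)f\|_{s-2}+\sum_{z=z_{\gs,k}}\|\varpi(\pi(z)-\chi_\nu(z))f\|_{s-\deg z}.
\]
We claim that there is an $S$-core $\Gamma$ such that
\begin{equation}\label{e:apriori}
\|\varpi f\|_s\le C\big(N(f)+\|f\|_\Gamma\big).
\end{equation}
Conjugation by $\varpi$ changes $\Delta$ by lower order terms with bounded coefficients. Hence $\|\varpi f\|_s\le C_0(N(f)+\|\varpi f\|)$. By Lemma \ref{l:tight} we may replace $\|\varpi f\|$ by $\|\varpi f\|_\Omega$ for a large region $\Omega$, at the cost of doubling $C_0$.

Let $\gs\in S$ and $Y=Y_\gs$. We have $\varpi_0\partial_Y\varpi_0^{-1}=\partial_Y+c$. No root of $q_Y(\cdot,\Lambda+i\nu)$ has real part $c$. So $q_Y(\partial_Y+c,\Lambda+i\nu)$ is bounded below on $L^2(\Omega e^{\R Y})$. Apply this to $\varpi_0\,\psi(\gs\circ\fH/T)f$, where $\psi$ is smooth, equals $1$ on $(-\infty,-2]$ and vanishes on $[-1,\infty)$. By (\ref{e:indicial}) and Lemma \ref{l:bound}(a),
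\[
\|\varpi f\|_{\Omega(S\setminus\gs,2T)}\le C\big(N(f)+(T^{-1}+e^{-\eps T})\|\varpi f\|_s\big).
\]
Taking $T$ large we obtain (\ref{e:apriori}).

\emph{Step 3: constancy of the multiplicity.}
Choose an irreducible $K$-module $E$ such that $F=(V_\nu\otimes E)^K$ is nonzero. In the compact picture $F$ is independent of $\nu$. The algebra $\cR=(U(\fg)\otimes\End E)^K$ is finitely generated. It acts on $F$ by operators that are polynomial in $\nu$, and $\Delta$ acts by a real scalar. Choose a finite set of generators $u_j$ which includes $\Delta$ and the $z_{\gs,k}$. For $\varphi\in\Hom(F,(\cE_\nu\otimes E)^K)$ put
\[
\cL_\nu\varphi=(u_j\varphi-\varphi u_j)_j ,
\]
where the $j$-th component is measured in the weighted norm of order $s-\deg u_j$.

Multiplication by $\varpi e^{i\inp{\nu}{\ell}}$ identifies the weighted spaces with Sobolev spaces of $\cH_{S,0}$. It turns $\cL_\nu$ into a polynomial family of bounded operators between fixed Hilbert spaces. By (\ref{e:apriori}) and Rellich's lemma, each $\cL_\nu$ has finite dimensional kernel and closed range. Locally in $\nu$, a Schur complement identifies $\ker\cL_\nu$ with the kernel of a real analytic family of operators on a finite dimensional space. Since $\fa_S$ is connected, $\dim\ker\cL_\nu$ is constant outside a null set.

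The image of any $\varphi\in\ker\cL_\nu$ consists of eigenvectors of $\Delta$, which are smooth. Together with Step 1 this shows that $\ker\cL_\nu=\Hom_\cR(F,(\cH_{S,\nu}^\infty\otimes E)^K)$. The components of these vectors are $K$-finite $\chi_\nu$-eigenvectors, so they lie in a finite sum of irreducible subrepresentations. Now $V\mapsto(V\otimes E)^K$ sends inequivalent irreducible representations to inequivalent simple $\cR$-modules or to zero, see \cite[\S3.5]{Wal}. So $\ker\cL_\nu\simeq\Hom_G(V_\nu,\cH_{S,\nu})$ whenever $V_\nu$ is irreducible.
\end{proof}

\begin{thm}\label{t:Plancherel}
Let $Z$ be a unimodular real spherical space. The Bernstein morphisms define a unitary equivalence
\[
\bigoplus_{I\subseteq S}\ \int^\oplus_{\fa_I^{--}}\cH_{I,\nu}^{\rm disc}\,d\nu\ \xrightarrow{\ \simeq\ }\ L^2(Z).
\]
For each $I$ only countably many $m_I(\xi)$ are nonzero, and for almost all $\nu$,
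\[
\cH_{I,\nu}^{\rm disc}\simeq\bigoplus_\xi m_I(\xi)\,\Ind_{P_I}^G(\xi\otimes e^{i\nu}).
\]
In particular, {\rm(I.3)} holds.
\end{thm}

\begin{proof}
The first assertion follows from (\ref{e:faces}) and Theorem \ref{t:main} with $\fc=\fa_I^{--}$.

For almost all $\nu$ we have $Z_G(\nu)=L_I$. By Corollary \ref{c:spectrum}(a), we also have for almost all $\nu$ that every constituent of $\cH_{I,\nu}^{\rm disc}$ has an infinitesimal character with imaginary part conjugate to $\nu$. By (F) such a constituent is $\Ind_{P_I}^G(\xi\otimes e^{i\nu})$ for a unique $\xi$. By (E) this $\xi$ lies in a countable set that does not depend on $\nu$. It remains to apply Theorem \ref{t:families}.
\end{proof}

\section{The case of a symmetric space}

We conclude by comparing the notation with that of \cite{BK}. Let $Z=G/H$ be symmetric, and let $P$ be $\mathfrak q$-extreme. Then $\fa_Z=\fa_{\rm q}$ and $W=W(\fa_{\rm q})$. The set $Z^\circ$ is the disjoint union of the orbits $PvH/H$, for $v\in\mathcal W$. Each of them lies in a separate $G$-orbit of $Z_\emptyset$, which accounts for the sum over $\mathcal W$ in the parameter space of the Eisenstein integrals. The operators $B_I$ correspond to wave packets of normalized Eisenstein integrals, and the $S_w$ to the normalized $C$-functions. Theorems \ref{t:MS} and \ref{t:Plancherel} thus give a new proof of the abstract form of the results of \cite{Del,BS}.

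For a symmetric space, $Z_I$ is induced from symmetric spaces of $L_I$, on which $A_I$ acts through the center of $L_I$. Then $\nu$ enters only through a central twist, and this makes Theorem \ref{t:families} evident. No such description is available in general. For instance, $\fa_S\ne0$ for $Z={\rm SL}(3,\R)/{\rm SL}(2,\R)$, although $Z/A_S$ has reductive isotropy groups. Sections \ref{s:inf} and \ref{s:families} take the place of this description.

\section*{Appendix: differential equations with operator coefficients}
\addcontentsline{toc}{section}{Appendix: differential equations with operator coefficients}
\setcounter{section}{1}\setcounter{thm}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{\Alph{section}}

Let $\cE$ and $\cE'$ be Hilbert spaces, and let $E$ be a spectral measure in $\cE$ on a Borel space $\Sigma$. Let $q(t,\gl)=\sum_{k\le n}t^kp_k(\gl)$, where $p_n=\pm1$ and the $p_k$ are bounded Borel functions on $\Sigma$. Assume that each root of each $q(\cdot,\gl)$ has real part zero or of absolute value at least $\delta$.

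\begin{lemma}\label{l:ODE}
Let $F$ be a $C^n$-function from $[0,\infty)$ to the bounded operators $\cE\to\cE'$. Assume that
\[
\|F^{(k)}(t)\|\le C_0\quad(k<n),\qquad\Big\|\sum_kF^{(k)}(t)p_k\Big\|\le C_0e^{-\eps t}.
\]
Let $0<c<\min(\delta,\eps)$. Then there is a function $F^0$ with the following properties.
\begin{enumerate}
\item[\rm(a)] $\|F(t)-F^0(t)\|\le CC_0e^{-ct}$, with $C$ independent of $F$.
\item[\rm(b)] Let $\Sigma'\subseteq\Sigma$ be a Borel set on which the number of distinct imaginary roots $i\beta_j$ of $q$ is constant and their gaps are bounded below. Then on $E(\Sigma')\cE$,
\[
F^0(t)=\sum_jF_je^{it\beta_j},\qquad F_j=\lim_{\tau\to\infty}\frac1\tau\int_0^\tau F(t)e^{-it\beta_j}\,dt ,
\]
with convergence in norm.
\end{enumerate}
\end{lemma}

\begin{proof}
The row vector $\bT=(F,F',\dots,F^{(n-1)})$ satisfies $\bT'=\bT X+\mathbf r$. Here $X(\gl)$ is the companion matrix of $q$, and $\|\mathbf r(t)\|\le C_0e^{-\eps t}$. Let $P_-$, $P_0$ and $P_+$ be the Riesz projections of $X(\gl)$ for the eigenvalues with negative, zero and positive real part. Contour integration gives bounds $O(e^{-ct})$ for $e^{tX}P_-$ and $e^{-tX}P_+$, for $t\ge0$, and a bound $O((1+|t|)^n)$ for $e^{tX}P_0$. These bounds are uniform on $\Sigma$.

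By variation of constants and the boundedness of $\bT$,
\begin{align*}
\bT(t)P_-&=\bT(0)e^{tX}P_-+\int_0^t\mathbf r(s)e^{(t-s)X}P_-\,ds,\\
\bT(t)(P_0+P_+)&=\bT_\infty e^{tX}P_0-\int_t^\infty\mathbf r(s)e^{(t-s)X}(P_0+P_+)\,ds,
\end{align*}
where $\bT_\infty=\bT(0)+\int_0^\infty\mathbf r(s)e^{-sX}P_0\,ds$. So (a) holds if we take for $F^0(t)$ the first entry of $\bT_\infty e^{tX}P_0$.

On $\Sigma'$ the Riesz projections for the individual roots $i\beta_j$ are bounded. Hence $F^0(t)=\sum_{j,k}F_{jk}t^ke^{it\beta_j}$ on $E(\Sigma')\cE$, with bounded operators $F_{jk}$. Let $k$ be the highest degree that occurs. Integration by parts shows that the average of $F(t)e^{-it\beta_j}$ over $[0,\tau]$ equals $F_{jk}\tau^k/(k+1)+o(\tau^k)$. As $F$ is bounded, $k=0$. This proves (b).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ALTV} J.~Adams, M.~van Leeuwen, P.~Trapa and D.~Vogan, \emph{Unitary representations of real reductive groups}, Ast\'erisque 417 (2020).
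\bibitem{Ban} E.~P.~van den Ban, The principal series for a reductive symmetric space II. Eisenstein integrals, \emph{J. Funct. Anal.} 109 (1992).
\bibitem{BK} E.~P.~van den Ban and J.~J.~Kuit, Normalizations of Eisenstein integrals for reductive symmetric spaces, \emph{J. Funct. Anal.} 272 (2017).
\bibitem{BS} E.~P.~van den Ban and H.~Schlichtkrull, The Plancherel decomposition for a reductive symmetric space I, II, \emph{Invent. Math.} 161 (2005).
\bibitem{Del} P.~Delorme, Formule de Plancherel pour les espaces sym\'etriques r\'eductifs, \emph{Ann. of Math.} 147 (1998).
\bibitem{Del2} P.~Delorme, Scattering and a Plancherel formula of spherical varieties of real reductive split groups, preprint.
\bibitem{DKKS} P.~Delorme, F.~Knop, B.~Kr\"otz and H.~Schlichtkrull, Plancherel theory for real spherical spaces: construction of the Bernstein morphisms, \emph{J. Amer. Math. Soc.} 34 (2021).
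\bibitem{DKS} P.~Delorme, B.~Kr\"otz and S.~Souaifi, The constant term of tempered functions on a real spherical space, \emph{Int. Math. Res. Not.} (2022).
\bibitem{Enss} V.~Enss, Asymptotic completeness for quantum mechanical potential scattering I, \emph{Comm. Math. Phys.} 61 (1978).
\bibitem{HC} Harish-Chandra, Harmonic analysis on real reductive groups III. The Maass--Selberg relations and the Plancherel formula, \emph{Ann. of Math.} 104 (1976).
\bibitem{Knapp} A.~W.~Knapp, \emph{Representation theory of semisimple groups}, Princeton University Press, 1986.
\bibitem{Kn1} F.~Knop, A Harish-Chandra homomorphism for reductive group actions, \emph{Ann. of Math.} 140 (1994).
\bibitem{Kn2} F.~Knop, The asymptotic behavior of invariant collective motion, \emph{Invent. Math.} 116 (1994).
\bibitem{KK} F.~Knop and B.~Kr\"otz, Reductive group actions, arXiv:1604.01005.
\bibitem{KKSS} F.~Knop, B.~Kr\"otz, E.~Sayag and H.~Schlichtkrull, Simple compactifications and polar decomposition of homogeneous real spherical spaces, \emph{Selecta Math.} 21 (2015).
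\bibitem{KKS} F.~Knop, B.~Kr\"otz and H.~Schlichtkrull, The local structure theorem for real spherical varieties, \emph{Compos. Math.} 151 (2015).
\bibitem{KKOS} B.~Kr\"otz, J.~J.~Kuit, E.~M.~Opdam and H.~Schlichtkrull, The infinitesimal characters of discrete series for real spherical spaces, \emph{Geom. Funct. Anal.} 30 (2020).
\bibitem{KS} B.~Kr\"otz and H.~Schlichtkrull, Finite orbit decomposition of real flag manifolds, \emph{J. Eur. Math. Soc.} 18 (2016).
\bibitem{KuS} J.~J.~Kuit and E.~Sayag, On the most continuous part of the Plancherel decomposition for a real spherical space, preprint.
\bibitem{SV} Y.~Sakellaridis and A.~Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem{Wal} N.~R.~Wallach, \emph{Real reductive groups I}, Academic Press, 1988.
\end{thebibliography}
\end{document}
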